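# BSDE and degenerate diffusions with measurable coefficients: martingale representation without uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffusions generated by
$$\mathcal L=V_0+\tfrac12\sum a^{ij}V_iV_j+\sum b^iV_i .$$
The vector fields satisfy Hörmander's condition or are real-analytic, while $a$ and $b$ are only bounded and measurable, with $a$ uniformly positive. The martingale problem can have many solutions. We prove that every Markov process solving it has the martingale representation property, from every starting point. No uniqueness, invariant measure, sector condition or core is assumed. As a consequence, systems of backward stochastic differential equations with monotone generator are well posed. Their solution is $(u(X),Vu(X))$, where $u$ is a mild solution of the associated parabolic system and $Vu$ is its pointwise horizontal gradient.

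**Keywords:** backward stochastic differential equations, martingale representation, Markov processes, Hörmander vector fields, measurable coefficients

## 1 Introduction

Let $V_0=\partial_t+\bar V_0,V_1,\dots,V_k$ be smooth vector fields on $\mathbb R\times\mathbb R^d$, and put
$$\mathcal L=V_0+\frac12\sum_{i,j=1}^k a^{ij}V_iV_j+\sum_{i=1}^k b^iV_i,\tag{1.1}$$
with measurable $a$ and $b$. We are interested in the backward system
$$\mathcal Lu+f(\cdot,u,Vu)=0\quad\text{for } t<T,\qquad u=\varphi\quad\text{for } t=T,\tag{1.2}$$
where $Vu=(V_1u,\dots,V_ku)$. The method of Pardoux and Peng [19] solves (1.2) through a backward stochastic differential equation (BSDE) along a diffusion $X$ generated by $\mathcal L$. It requires that every martingale of $X$ be a stochastic integral with respect to the martingale part of $X$.

There are two classical ways to obtain this property for rough coefficients. The first is uniqueness in law, which gives extremality and hence representation (Jacod and Yor [7]; see also [25]). The second is the density of smooth functions in the domain of a Dirichlet form. It was used by Bally, Pardoux and Stoica [2] for symmetric operators. R.-C. Zhu [26], building on Qian and Ying [20], extended it to degenerate non-sectorial operators, under a core hypothesis and outside an exceptional set.

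Neither way is open for (1.1). Uniqueness in law fails even for elliptic operators [15, 22], and no form or reference measure is given. Krylov's selection procedure [10] constructs particular extremal solutions. It says nothing about a Markov process obtained otherwise, for example by smoothing the coefficients.

Our main result, Theorem 4.2, is that **the Markov property alone implies the representation property**. It holds under Hörmander's condition, and for all real-analytic vector fields with no bracket condition. Theorem 5.1 then solves the BSDE from every starting point and identifies its integrand with a classical derivative of $u$.

The proof does not approximate $u$ by smooth functions. Let $Y=u(X)$ be a martingale and $Y^\parallel$ its projection on the stochastic integrals. We prove, locally,
$$d\langle Y\rangle\le C\,d\langle Y^\parallel\rangle,\tag{1.3}$$
with $C$ independent of $u$. By density (1.3) extends to all square-integrable martingales, so every orthogonal martingale vanishes. The idea behind (1.3) is that a Girsanov transformation can steer $X$ to any attainable point without affecting the orthogonal part of $Y$. Hence $Y^\parallel$ alone controls the oscillation of $u$ on the attainable set.

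As a tool we need estimates of Krylov–Safonov type [11]. For degenerate operators these were known under Cordes–Landis conditions, for instance in [1]. The kinetic case was recently settled by Hao and Zhang [6] and by Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu [12]. We prove the form needed here, adapting the freezing argument of De Philippis and Rindler [4] (see [5] for Carnot groups).

The result has limits. It does not give uniqueness in law, and $u$ may depend on the Markov process. Zhu's setting allows measurable directions of degeneracy and is not contained in ours. For such directions the Markov property alone is not enough (Example 6.3). We leave open the case of smooth vector fields violating condition (A3) below.

Section 2 contains the assumptions and the geometry, and Section 3 the estimates for the linear equation. Martingale representation is proved in Section 4 and applied to BSDEs in Section 5. Section 6 gives examples. One technical proof is placed in the Appendix.

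## 2 Preliminaries

### 2.1 Assumptions

Let $E=\mathbb R^{1+d}$, and let $\mathsf t(x)$ be the time coordinate of $x\in E$. We assume the following.

**(A1)** $V_0,\dots,V_k$ are smooth, $V_0\mathsf t=1$, and $V_i\mathsf t=0$ for $i\ge1$.

**(A2)** $a$ and $b$ are Borel, $a$ is symmetric, $\lambda I\le a\le\lambda^{-1}I$ and $|b|\le\lambda^{-1}$, for some $\lambda\in(0,1]$.

**(A3)** Let $\mathfrak g(x)$ be the set of values at $x$ of the Lie algebra generated by $V_0,\dots,V_k$. An integral manifold of $\mathfrak g$ passes through every point.

Condition (A3) holds under Hörmander's condition $\mathfrak g(x)=\mathbb R^{1+d}$. It also holds if $\dim\mathfrak g$ is constant, or if the fields are real-analytic [16]. The maximal connected integral manifolds are called *leaves*. On each leaf Hörmander's condition holds.

A *Markov family* for $\mathcal L$ is a Borel family $(P^x)_{x\in E}$ of laws on $C([0,\infty);E)$ such that, under $P^x$:

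- $X_0=x$;
- $\psi(X_t)-\int_0^t\mathcal L\psi(X_s)\,ds$ is a martingale for every $\psi\in C_c^\infty(E)$;
- the conditional law of $X_{t+\cdot}$ given $(X_s)_{s\le t}$ is $P^{X_t}$.

We write $(\mathcal F_t)$ for the usual augmentation of the filtration of $X$, and $\mathsf M$ for the local martingale part of $X$.

Let $V$ be the matrix with columns $V_1,\dots,V_k$, let $\sigma=V\sqrt a$, and let $\sigma^+$ be its pseudo-inverse. With an independent Brownian motion $W'$, set
$$M=\int\sqrt a\,\big(\sigma^+d\mathsf M+(I-\sigma^+\sigma)\,dW'\big),\qquad N=M+\int b\,dt,$$
the coefficients being evaluated at $X$. Then $d\langle M\rangle=a\,dt$, $d\mathsf M=V\,dM$, and
$$dX=V_0(X)\,dt+\sum_iV_i(X)\circ dN^i.\tag{2.1}$$
An $(\mathcal F_t)$-martingale orthogonal to $\mathsf M$ is orthogonal to $M$.

Equation (2.1) is a rough differential equation, solved path by path [3]. It has locally unique solutions forwards and backwards, and it can be solved inside any integral manifold. Therefore $X$ stays in the leaf of its starting point and is continuous for the leaf topology.

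**Local reduction.** Let $O$ be a relatively compact open subset of a chart of a leaf, with $\mathsf t$ as first coordinate. Cut off the spatial parts of the $V_i$ outside a neighbourhood of $\bar O$. Add fields $(1-\psi)\partial_l$, where $\psi$ is a cutoff equal to $1$ near $\bar O$ and supported in that neighbourhood, and drive them by independent Brownian motions. The new system satisfies Hörmander's condition on a whole Euclidean space, and is that of the heat equation outside a compact set. Its solution agrees with $X$ until the exit time $\tau_O$.

In the rest of Section 2, in Section 3 and in the Appendix we work with such a system. Constants $c,C$ depend only on it and on $\lambda$, and all radii are smaller than a fixed small $r_0$.

An *admissible process* is a solution of (2.1) with a deterministic starting point, where $N=M+\int b_s\,ds$, $d\langle M\rangle=a_s\,ds$, and $a_s,b_s$ are any predictable processes obeying the bounds in (A2). Given the past at a stopping time, the future of an admissible process is again admissible.

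### 2.2 Balls

Give $V_0$ weight $2$ and the other fields weight $1$. For a word $J$ of weight $|J|$, let $V_J$ be the corresponding product and $V_{[J]}$ the corresponding commutator. Choose $m$ such that the commutators of weight at most $m$ span everywhere.

Let $B(x,r)$ be the set of endpoints of paths on $[0,1]$ that start at $x$ and have velocity $\sum_{|J|\le m}c_JV_{[J]}$, with $|c_J|<r^{|J|}$. These are the balls of a metric $\varrho$, and
$$|\mathsf t(x)-\mathsf t(y)|\le\varrho(x,y)^2 .$$
In particular, **a solution of (2.1) spends time at most $2r^2$ in a ball of radius $r$.** We use the following results of [17, 23].

**(B1)** Lebesgue measure is doubling: $|B(x,Kr)|\le CK^Q|B(x,r)|$ for $K\ge1$ and some $Q$.

**(B2)** There are diffeomorphisms $\Phi_{x,r}$ from the Euclidean unit ball $\mathbb B$ into $B(x,r)$, with $\Phi_{x,r}(0)=x$ and $B(x,cr)\subset\Phi_{x,r}(\frac12\mathbb B)$. The pullbacks of $r^2V_0,rV_1,\dots,rV_k$ are bounded in $C^\infty$, and their commutators of weight at most $m$ span, uniformly in $x$ and $r$.

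In these charts a $\varrho$-ball of radius $\varepsilon r$ lies between Euclidean balls of radii $c\varepsilon^m$ and $C\varepsilon$. The charts also provide cutoffs $\phi\in C_c^\infty(B(x,r))$, equal to $1$ on $B(x,r/2)$, with $|V_J\phi|\le C_Jr^{-|J|}$.

By (B1), the covering lemmas and the maximal inequality hold. A *Whitney cover* of an open set $\Omega$ of small measure consists of balls $B_j=B(y_j,r_j)$ such that:

- the $\frac12B_j$ cover $\Omega$;
- the $2B_j$ lie in $\Omega$ and have bounded overlap;
- each $CB_j$ meets $\Omega^c$.

It carries a partition of unity $\chi_j\in C_c^\infty(B_j)$ with $|V_J\chi_j|\le C_Jr_j^{-|J|}$.

### 2.3 Attainable sets

We use rough paths as in [3], with $p=5/2$. A *driver* is a pair $(\tau,\mathbf h)$ on a compact interval, where $\tau$ is continuous, nondecreasing and starts at $0$, and $\mathbf h$ is a weak geometric $p$-rough path in $\mathbb R^k$. Its *size* is $\tau_{\rm end}^{1/2}+\|\mathbf h\|_{p\text{-var}}$, computed with the Carnot–Carathéodory norm.

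Let $\mathcal A(x,r)$ be the set of endpoints of solutions of
$$d\gamma=V_0\,d\tau+\textstyle\sum_i V_i\,d\mathbf h^i,\qquad\gamma_0=x,$$
over all drivers of size at most $r$. Size is subadditive under concatenation. This and (B2) give
$$\mathcal A(x,r)\subset B(x,Cr),\qquad \mathcal A(y,s)\subset\mathcal A(x,r+s)\quad\text{if }y\in\mathcal A(x,r).\tag{2.2}$$

For an admissible process, let $n_t$ be the size on $[0,t]$ of the driver formed by time and the Stratonovich lift of $N$. It is continuous, increasing and adapted. By the Burkholder–Davis–Gundy inequality for enhanced martingales [3, Ch. 14],
$$X_t\in\mathcal A(X_0,n_t),\qquad E\,n_{r^2}^4\le Cr^4 .\tag{2.3}$$

The next lemma is a uniform version of the Stroock–Varadhan support theorem [24].

**Lemma 2.1.** For each $\varepsilon\in(0,\frac12)$ there is $C_\varepsilon$ with the following property. Let $X$ be admissible from $x$, and let $y\in\mathcal A(x,r)$. There are $S\le2r^2$ and a predictable $\theta$, with $|\theta|\le C_\varepsilon/r$, such that the measure $\mathbb Q=L\cdot P$, where $L=\mathcal E(\int a^{-1}\theta\cdot dM)_S$, satisfies
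$$\mathbb Q\big(n_S<6r,\ \varrho(X_S,y)<\varepsilon r\big)\ge1-\varepsilon .$$
Moreover $\|L\|_3\le C_\varepsilon$, and so $P(\varrho(X_S,y)<\varepsilon r)\ge c_\varepsilon>0$.

*Proof.* Rescale the drivers so that $r=1$, and work in a chart $\Phi_{x,Cr}$ containing all solutions with drivers of size at most $6r$. The vector fields then range over a bounded subset of $C^\infty$.

After reparametrization, drivers of size at most $1$ are bounded in Hölder norm. Compactness, geodesic approximation and continuity of the Itô–Lyons map [3, Chs. 8, 10] give a finite family of Lipschitz controls $h:[0,S]\to\mathbb R^k$, with $S\le2$ and size less than $5$, such that one of them leads from $x$ to within $\varepsilon/2$ of $y$. The family depends only on $\varepsilon$.

Fix this $h$. Choose $\theta$ so that, under $\mathbb Q$, the dr of $N$ is $\dot h-\kappa(N-h)$ until $|N-h|$ reaches $1$, and put $\theta=0$ afterwards. Until that time $N-h$ equals the solution of
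$$dD=-\kappa D\,dt+dM',\qquad D_0=0,$$
where $M'=M-\int\theta\,dt$ is a $\mathbb Q$-martingale. Write $D_{s,t}=D_t-D_s$. For every $q<\infty$,
$$\|D_t\|_q\le C_q\kappa^{-1/2},\qquad\|D_{s,t}\|_q\le C_q\min(|t-s|,\kappa^{-1})^{1/2}.$$
Since the drift is radial, the area $A_{s,t}=\int_s^tD_{s,v}\wedge dD_v$ has the two expressions
$$\int_s^tD_v\wedge dM'_v-D_s\wedge D_{s,t}\qquad\text{and}\qquad\int_s^tD_{s,v}\wedge dM'_v-\kappa\int_s^tD_{s,v}\wedge D_v\,dv .$$
Use the first when $|t-s|\ge1/\kappa$ and the second otherwise. For $\gamma\in(\frac25,\frac12)$ we obtain
$$\|D_{s,t}\|_q+\|A_{s,t}\|_q^{1/2}\le C_q\,\kappa^{\gamma-1/2}|t-s|^\gamma .$$
By Kolmogorov's criterion, the lift of $D$ tends to zero in the $\frac25$-Hölder rough path metric as $\kappa\to\infty$. Hence the lift of $N$ tends to that of $h$ in $\mathbb Q$-probability, uniformly over admissible processes. Take $\kappa$ large. The bound on $L$ follows from those on $\theta$ and $S$. $\square$

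**Lemma 2.2.** There is $c_0>0$ such that, for all $x$ and $r$, there are $x^\pm\in B(x,r)$ with
$$B(x^+,c_0r)\subset\mathcal A(y,r)\ \text{ for }y\in B(x,c_0r),\qquad B(x,c_0r)\subset\mathcal A(y,r)\ \text{ for }y\in B(x^-,c_0r).$$

*Proof.* Suppose this fails with $c_0=1/n$ at $(x_n,r_n)$. Along a subsequence, the rescaled fields of (B2) converge smoothly to a bracket-generating system $W_0,\dots,W_k$.

By Krener's theorem [9], some composition of flows of $W_0$ and the $W_0+W_i$, applied to $0$, has full rank as a function of the flow times, at arbitrarily small positive times. The same holds for the reversed flows. By the implicit function theorem, both inclusions hold with fixed Euclidean balls for all nearby systems. This is a contradiction for large $n$. $\square$

## 3 The Linear Equation

### 3.1 Hitting estimates

**Proposition 3.1.** There are $\delta,c>0$ with the following property. Let $B=B(x,r)$, and let $A\subset B$ be Borel with $|B\setminus A|\le\delta|B|$. Every admissible process starting in the closure of $\frac12B$ satisfies
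$$E\int_0^\infty1_A(X_t)\,dt\ge cr^2 .$$

The proof is in the Appendix. We say that $X$ *visits* $A$ if it spends positive Lebesgue time there. In Proposition 3.1 this has probability at least $c/2$.

**Proposition 3.2.** There are $K_0,c>0$ such that, for all $x$ and $\rho$, there is a ball $B'\subset B(x,K_0\rho)$ with the following property. If $A\subset B'$ is Borel and $|A|\ge\frac12|B'|$, every admissible process starting in $B(x,\rho)$ visits $A$ with probability at least $c$.

*Proof.* We use a version of the covering argument of [11].

Apply Lemma 2.2 at scale $2s/c_0$, and then Lemma 2.1. They associate with each ball $B=B(y,s)$ a ball $B^-\subset B(y,Cs)$ of radius $2s$. From every point of $B^-$, an admissible process enters $\frac12B$ with probability at least $c$.

Call $B$ *full* for a set $F$ if $|B\setminus F|\le\delta|B|$. Let $A\subset B(z,\rho)$ have at least half the measure of this ball. Put $A_0=A$ and
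$$A_{n+1}=A_n\cup\bigcup\{B^-: B\text{ is full for }A_n\text{ and has radius at most }\rho\}.$$
Then $A_n\subset B(z,C(n+1)\rho)$. By Proposition 3.1, conditioning and induction, $A$ is visited with probability at least $c^n$ from every point of the balls added in the first $n$ steps.

Suppose no ball of radius in $(\rho/2,\rho]$ is full for $A_n$. At a density point of $A_n$, take a small full ball and apply $B\mapsto B^-$ until a ball $B^*$ that is not full is reached. The radii double at each step, so the density point lies in $CB^*$. Also
$$B^*\subset A_{n+1},\qquad|B^*\setminus A_n|>\delta|B^*| .$$
Vitali's lemma gives $|A_{n+1}|\ge(1+c)|A_n|$.

By (B1), $|A_n|\le C(n+1)^Q|A|$, so this can happen only for boundedly many consecutive $n$. Hence there is a ball of radius $\rho$, contained in $B(z,C_1\rho)$, from which $A$ is visited with probability at least $c$.

Finally, apply Lemma 2.2 at $x$ with scale $C_1\rho/c_0$, and take $z=x^+$ and $B'=B(z,\rho)$. By Lemma 2.1, the ball just found is entered from $B(x,\rho)$ with probability at least $c$. $\square$

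**Corollary 3.3.** There is $\gamma>0$ such that, for bounded $O$, Borel $F\subset O$ and admissible $X$,
$$\mu(F):=E\int_0^\infty1_F(X_t)\,dt\le C_O|F|^\gamma .$$

*Proof.* We may assume that $F$ is open and has small measure. Let $F'$ be the union of the balls in which $F$ has density greater than a small constant $\delta'$. Then $F\subset F'$, $|F'|\le C|F|$, and $F'$ lies within distance $C|F|^{1/Q}$ of $F$.

The Whitney balls of $F'$ satisfy $|F\cap B_j|\le\delta|B_j|$. Proposition 3.1, applied at the entrance time of $\frac12B_j$, gives $\mu(\frac12B_j)\le C\mu(B_j\setminus F)$. Summing over $j$ yields $\mu(F)\le C\mu(F'\setminus F)$, that is, $\mu(F)\le(1-c)\mu(F')$. Iterate this $c\log(1/|F|)$ times. $\square$

### 3.2 Oscillation on attainable sets

**Definition 3.4.** Let $u$ be bounded and Borel on an open set $O$, and let $G\ge0$ and $\beta\in[1,2]$. An admissible process starting at $y\in O$ *carries* $u$ if there are a càdlàg square-integrable martingale $\mathcal M$, with $E\mathcal M_0=u(y)$, and a progressive process $g$ such that, almost surely,
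$$u(X_t)=\mathcal M_t-\int_0^tg_s\,ds\qquad\text{for a.e. }t<\tau_O,$$
and
$$\Big\|\int_0^{\rho^2\wedge\tau_O}|g_s|\,ds\Big\|_2\le G\rho^\beta\qquad(\rho\le1).$$
We write $u\in\mathcal H(O,G,\beta)$ if such a process exists from every $y\in O$.

Let $\omega(x,r)$ be the oscillation of $u$ on $\mathcal A(x,r)$. In the next two results $u\in\mathcal H(O,G,\beta)$, and $B(x,Cr)\subset O$ for a large fixed $C$.

**Proposition 3.5.** There is $\alpha\in(0,1)$ such that $u$ is locally $\alpha$-Hölder for $\varrho$, with bounds depending on $u$ only through $\|u\|_\infty$ and $G$. Moreover,
$$|u(y)-u(y')|\le C\Big(\frac{\varrho(y,y')}r\Big)^\alpha\big(\omega(x,2r)+Gr^\beta\big),\qquad y,y'\in\mathcal A(x,r).\tag{3.1}$$

*Proof.* Put $\rho_l=2K_1^l\varrho(y,y')$ and
$$S_l=B(y,\rho_l)\cap\mathcal A(x,r+\rho_l).$$
We consider those $l$ for which $\rho_{l+1}\le r$.

By (2.3), we can choose $K$ so that the visit in Proposition 3.2, for $B(y,\rho_l)$, occurs with probability at least $c/2$ before the time $\sigma$ at which $n_t=K\rho_l$. By (2.2), we can then choose $K_1$ so that a process starting in $S_l$ remains in $S_{l+1}$ while $n_t\le2K\rho_l$.

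Let $m_-$ and $m_+$ be the infimum and supremum of $u$ on $S_{l+1}$, and let $\bar m$ be their mean. Replacing $u$ by $-u$ if necessary, we may assume that $\{u\ge\bar m\}$ fills at least half of the ball $B'$ of Proposition 3.2.

Take a process carrying $u$ from $z\in S_l$, and put $Y=\mathcal M-\int g$. By right continuity, $Y\ge m_-$ on $[0,\sigma]$. With probability at least $c/2$, $Y$ reaches $[\bar m,\infty)$ before $\sigma$. Optional stopping gives
$$u(z)\ge m_-+\tfrac c4(m_+-m_-)-CG\rho_l^\beta .$$
Thus
$$\operatorname{osc}_{S_l}u\le(1-\tfrac c4)\operatorname{osc}_{S_{l+1}}u+CG\rho_l^\beta,$$
and iteration proves (3.1). The same argument with $S_l=B(y,\rho_l)$ proves local Hölder continuity. $\square$

Consequently, the identity in Definition 3.4 holds for all $t<\tau_O$.

For a process carrying $u$ from $x$, write
$$\mathcal M=u(x)+\int Z\cdot dM+\mathcal M^\perp,$$
with $\mathcal M^\perp$ orthogonal to $M$, and set
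$$\zeta(r)=r\Big(r^{-2}E\int_0^{r^2\wedge\tau_O}|Z_s|^{3/2}\,ds\Big)^{2/3}.$$
The following is the central estimate. The orthogonal martingale does not appear in it.

**Proposition 3.6.** For every $\varepsilon>0$ there is $C_\varepsilon$, independent of $u$, $x$ and $r$, such that
$$\omega(x,r)\le\varepsilon\,\omega(x,12r)+C_\varepsilon\big(\zeta(12r)+Gr^\beta\big).\tag{3.2}$$

*Proof.* Let $y\in\mathcal A(x,r)$. Apply Lemma 2.1 with a parameter $\varepsilon'$, and put $\sigma=S\wedge\inf\{t:n_t=6r\}$. Both $X_\sigma$ and $y$ lie in $\mathcal A(x,6r)$. By (3.1),
$$E^{\mathbb Q}|u(X_\sigma)-u(y)|\le C\varepsilon'^{\,\alpha}\big(\omega(x,12r)+Gr^\beta\big).$$
The process $\mathcal M^\perp$ remains a martingale under $\mathbb Q$. Hence
$$E^{\mathbb Q}u(X_\sigma)-u(x)=E^{\mathbb Q}\int_0^\sigma(Z\cdot\theta-g)\,ds .$$
By Hölder's inequality and the bounds on $\theta$ and $L$, the right side is at most $C_{\varepsilon'}(\zeta(12r)+Gr^\beta)$ in absolute value. Take the supremum over $y$ and choose $\varepsilon'$ small. $\square$

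## 4 Martingale Representation

Assume (A1)–(A3). Fix a Markov family and a point $x$, and work under $P^x$. For a square-integrable martingale $Y$, let $Y^\parallel$ be its projection on the stochastic integrals with respect to $\mathsf M$. By Section 2.1 this is also its projection on the integrals with respect to $M$.

**Lemma 4.1.** Let $\varphi$ be bounded and Borel, and put $u(y)=E^y\varphi(X_{T-\mathsf t(y)})$ for $\mathsf t(y)<T$. Then $Y=u(X)$ is a continuous martingale on $[0,T-\mathsf t(x))$. For every set $O$ as in the local reduction, in the leaf of $x$,
$$1_O(X)\,d\langle Y\rangle\le C_O\,d\langle Y^\parallel\rangle,\tag{4.1}$$
where $C_O$ does not depend on $\varphi$ or $T$.

*Proof.* The Markov property gives $u\in\mathcal H(O\cap\{\mathsf t<T\},0,2)$. By Proposition 3.5, $u$ is continuous on the leaf, and so $Y$ is continuous.

Fix $s<s'<T-\mathsf t(x)$, $\Gamma\in\mathcal F_s$ and $0\le\chi\in C_c(O)$. For $r\le r_1$, with $r_1$ small depending on $\chi$ and $s'$, define
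$$J(r)=r^{-2}\int_s^{s'}E\big[1_\Gamma\,\chi(X_t)\,\omega(X_t,r)^2\big]\,dt .$$
Here $\omega(\cdot,r)$ is a supremum of continuous functions, hence Borel. For a continuous integrable increasing process $A$, define
$$I_r(A)=r^{-2}\int_s^{s'}E\big[1_\Gamma\,\chi(X_t)(A_{t+r^2}-A_t)\big]\,dt .$$
By Fubini's theorem and dominated convergence, $I_r(A)$ is bounded and tends, as $r\to0$, to
$$I(A)=E\Big[1_\Gamma\int_s^{s'}\chi(X)\,dA\Big].$$

**Step 1: $J$ is controlled by $Y^\parallel$.** Apply (3.2) to the conditional law given $\mathcal F_t$. By Jensen's inequality,
$$\zeta(r)^2\le\lambda^{-1}E\big[\langle Y^\parallel\rangle_{t+r^2}-\langle Y^\parallel\rangle_t\,\big|\,\mathcal F_t\big].$$
Choosing $\varepsilon=1/24$, squaring and integrating, we get
$$J(r)\le\tfrac12J(12r)+C\,I_{12r}(\langle Y^\parallel\rangle).$$
Since $u$ is bounded, $J$ is bounded on $[r_1/12,r_1]$. Iteration shows that $J$ is bounded on $(0,r_1]$ and that
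$$\limsup_{r\to0}J(r)\le2C\,I(\langle Y^\parallel\rangle).\tag{4.2}$$
The constant does not depend on $r_1$.

**Step 2: $J$ controls $Y$.** Split according to the size of the driver on $[t,t+r^2]$. By (2.3), when $X_t\in\operatorname{supp}\chi$,
$$E\big[(Y_{t+r^2}-Y_t)^2\,\big|\,\mathcal F_t\big]\le C\sum_{l\ge0,\ 2^lr\le r_1}16^{-l}\,\omega(X_t,2^lr)^2+C\|\varphi\|_\infty^2\frac{r^4}{r_1^4}.$$
Therefore
$$I_r(\langle Y\rangle)\le C\sum_{l\ge0,\ 2^lr\le r_1}4^{-l}J(2^lr)+o(1).$$
Letting $r\to0$ and using (4.2) gives $I(\langle Y\rangle)\le C\,I(\langle Y^\parallel\rangle)$. The sets $\Gamma\times(s,s']$ generate the predictable $\sigma$-field, and $\chi$ is arbitrary. This proves (4.1). $\square$

**Theorem 4.2.** Assume (A1)–(A3), and let $(P^x)$ be any Markov family for $\mathcal L$. For every $x\in E$ and every $\xi\in L^2(\mathcal F_\infty,P^x)$ there is a predictable row vector $H$ such that
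$$\xi=E^x\xi+\int_0^\infty H_s\,d\mathsf M_s,\qquad E^x\int_0^\infty|H_sV(X_s)|^2ds\le\lambda^{-1}E^x\xi^2 .$$
The process $HV(X)$ is unique $dt\times P^x$-a.e. Moreover, $P^x$ is an extreme point of the set of all solutions, Markov or not, of the martingale problem starting at $x$.

*Proof.* First let $\xi$ be a finite sum of products of bounded Borel functions of $X_{t_1},\dots,X_{t_n}$, where $0=t_0<t_1<\dots<t_n$. Put $Y_t=E^x[\xi\mid X_s,\ s\le t]$.

On $[t_{i-1},t_i)$ the Markov property gives
$$Y_t=\sum_l\alpha_l\,u_l(X_t).$$
The sum is finite, the $\alpha_l$ are bounded and $\mathcal F_{t_{i-1}}$-measurable, and the $u_l$ are as in Lemma 4.1 with a common terminal time. So $Y$ is continuous on these intervals. It is also left continuous at $t_i$, because $X_{t_i}$ is determined by the strict past. Thus $Y$ is a continuous $(\mathcal F_t)$-martingale with $Y_0=E^x\xi$.

Inequality (4.1) holds simultaneously for all rational linear combinations of the $u_l$. By bilinearity and continuity it holds for the coefficients $\alpha_l$. Hence
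$$E^x\int_0^\infty1_O(X)\,d\langle Y\rangle\le C_O\,E^x\langle Y^\parallel\rangle_\infty .\tag{4.3}$$

Such $\xi$ are dense in $L^2$. Therefore every $L^2$-bounded martingale is continuous, has a deterministic initial value, and satisfies (4.3).

If $Y$ is orthogonal to $\mathsf M$, the right side of (4.3) vanishes. Countably many sets $O$ cover the leaf of $x$, so $\langle Y\rangle=0$. This proves the representation. The bound and the uniqueness follow from the Itô isometry. By [7], the representation property and the triviality of $\mathcal F_0$ imply extremality. $\square$

**Proposition 4.3.** Assume (A1), (A2) and Hörmander's condition on $E$. Suppose that $V_0,\dots,V_k$ and the vectors $(V_i\cdot\nabla)V_j$, $i,j\ge1$, have at most linear growth. Then a Markov family exists.

*Proof.* Choose smooth $a_n,b_n$ satisfying (A2) and converging a.e. to $a,b$. The corresponding Markov families are tight, locally uniformly in the starting point.

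By Proposition 3.5, the functions $y\mapsto E_n^y\varphi(X_{T-\mathsf t(y)})$, $|\varphi|\le1$, are locally equicontinuous on $\{\mathsf t<T\}$. Along a subsequence they converge locally uniformly for rational $T$ and countably many $\varphi$ dense in $C_0(E)$. By tightness they converge for all $T$ and all bounded continuous $\varphi$. Thus the finite-dimensional distributions converge from every starting point, and the limit laws have the Markov property.

Corollary 3.3 holds locally, uniformly in $n$, and passes to the limit laws. Together with the theorems of Lusin and Egorov, it allows us to pass to the limit in the martingale problem. $\square$

## 5 BSDEs and the Non-linear Equation

Let $f:E\times\mathbb R^l\times\mathbb R^{l\times k}\to\mathbb R^l$ and $\varphi:E\to\mathbb R^l$ be Borel. We impose conditions of the type used in [26].

**(H1)** $|f(x,y,z)-f(x,y,z')|\le C|z-z'|$.

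**(H2)** $\langle y-y',f(x,y,z)-f(x,y',z)\rangle\le C|y-y'|^2$.

**(H3)** $f$ is continuous in $y$.

**(H4)** $\varphi$ is bounded, and $\sup_{x\in E,\,|y|\le\rho}|f(x,y,0)|<\infty$ for each $\rho$.

We say that $u$ has *horizontal gradient* $Vu(y)$ at $y$ if
$$u\Big(\exp\big(\textstyle\sum_i\eta^iV_i\big)y\Big)=u(y)+Vu(y)\eta+o(|\eta|)\qquad(\eta\to0\text{ in }\mathbb R^k).$$

**Theorem 5.1.** Assume (A1)–(A3) and (H1)–(H4), and fix a Markov family. Let $x$ be any point with $S:=T-\mathsf t(x)>0$. Under $P^x$, the equation
$$Y_t=\varphi(X_S)+\int_t^Sf(X_s,Y_s,Z_s)\,ds-\int_t^SH_s\,d\mathsf M_s,\qquad Z=HV(X),$$
has a unique solution $(Y,Z)$ with $Y$ bounded and $E^x\int_0^S|Z|^2ds<\infty$.

There is a bounded Borel function $u$ on $\{\mathsf t<T\}$, independent of $x$ and locally Hölder on each leaf, such that $Y_t=u(X_t)$ for $t<S$. For $dt\times P^x$-a.e. time and path, $u$ has a horizontal gradient at $X_t$, and $Z_t=Vu(X_t)$. In particular $u$ is a mild solution of (1.2):
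$$u(x)=E^x\varphi(X_S)+E^x\int_0^Sf\big(X_s,u(X_s),Vu(X_s)\big)\,ds .$$

*Proof.* **Step 1: the BSDE.** Once martingale representation is available, existence and uniqueness for monotone generators are standard [13]. So is the construction of $u$ with $Y_t=u(X_t)$ a.s. for each $t$. For integrals against the martingale part of a Markov process, see [2] and [26, Proposition 5.3 and the first part of Theorem 5.4]. Those arguments use only the Markov property and the representation theorem, so they apply by Theorem 4.2. The usual Itô estimate for $|Y|^2$ gives
$$|Y|\le C,\qquad E^x\int_0^S|Z|^2ds\le C,$$
uniformly in $x$ with $\mathsf t(x)$ bounded below. Boundedness of $u$ is understood on such time strips.

**Step 2: continuity.** Take $O$ as in the local reduction, with $\bar O\subset\{\mathsf t<T\}$. Since $|f(X,Y,Z)|\le C(1+|Z|)$, each component of $u$ belongs to $\mathcal H(O,G,1)$ for some $G$. By Proposition 3.5, $u$ is $\alpha$-Hölder on $\bar O_1$ for every $O_1\Subset O$.

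The BSDE and (2.3) now give
$$E^y\int_0^{\rho^2\wedge\tau_{O_1}}|Z|^2ds\le C\rho^{2\alpha}\qquad(y\in O_1).$$
Hence each component of $u$ belongs to $\mathcal H(O_1,G',1+\alpha)$ for some $G'$.

**Step 3: the gradient.** The process $|Z|^{3/2}$ lies in $L^{4/3}(dt\times P^x)$, and so does its maximal function in time. Lebesgue differentiation and conditional dominated convergence give, for a.e. time and path,
$$h^{-1}E^x\Big[\int_t^{t+h}|Z_s-Z_t|^{3/2}ds\,\Big|\,\mathcal F_t\Big]\to0\qquad(h\to0).$$
Fix such a time and path, and put $y=X_t$ and $\psi(z)=H_tz$. Then $V\psi(y)=Z_t$.

Near $y$, each component of $u-\psi$ belongs to a class $\mathcal H(O_1,G'',1+\alpha)$. Under the conditional law its integrand is the corresponding row of $Z_s-V\psi(X_s)$, so $\zeta(r)=o(r)$. Applying (3.2) to this component, with $\varepsilon=1/24$, gives
$$\frac{\omega(y,r)}r\le\frac12\,\frac{\omega(y,12r)}{12r}+o(1).$$
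Thus $\omega(y,r)=o(r)$. Since $\exp(\sum\eta^iV_i)y\in\mathcal A(y,|\eta|)$, the horizontal gradient of $u$ at $y$ exists and equals $Z_t$. Taking expectations in the BSDE gives the mild equation. $\square$

## 6 Examples

**Example 6.1** (Kinetic equations). Let
$$\mathcal L=\partial_t+v\cdot\nabla_q+\tfrac12a(t,q,v):\nabla_v^2+b(t,q,v)\cdot\nabla_v,$$
with $a,b$ as in (A2). Proposition 4.3 and Theorems 4.2 and 5.1 apply, with $Z=\nabla_vu$. Uniqueness in law can fail: take $b=0$ and $a=a(v)$ from [15, 22]. The same results hold for Kolmogorov chains of any length.

**Example 6.2** (Subelliptic and analytic equations). Theorems 4.2 and 5.1 apply to the horizontal fields of any Carnot group and to Grushin fields. They apply to $V_1=\partial_v$, $V_0=\partial_t+v^2\partial_q$, where $q$ can only increase and attainable sets are one-sided. They also apply to arbitrary polynomial vector fields, whatever their Lie algebra.

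**Example 6.3** (The degeneracy needs some structure). Let $s:\mathbb R\to\mathbb R$ be smooth with $s'\ge0$ and $s'=1$ outside a compact set. Suppose $F=\{s'=0\}$ is nowhere dense and has positive measure.

For a Brownian motion $W$, the process $X=s(W)$ is strong Markov and solves a martingale problem with bounded continuous coefficients. It generates the filtration of $W$, and its martingale part is $\int s'(W)\,dW$. The nonzero martingale $\int1_F(W)\,dW$ is orthogonal to this part. So Theorem 4.2 does not extend to all degenerate operators.

## Appendix. Proof of Proposition 3.1

Write $V^2w=(V_iV_jw)_{1\le i,j\le k}$. Fix a constant matrix $a_*$ obeying (A2), and put $\mathcal L_*=V_0+\frac12a_*:V^2$. Constants may now depend on $a_*$. We use two known estimates.

- The estimate of Rothschild and Stein [21]: $\|V^2w\|_{L^2(U)}\le C(\|\mathcal L_*w\|_{L^2(U')}+\|w\|_{L^2(U')})$ for $U\Subset U'$.
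- The interior estimate of Hörmander and Kohn [8], applied in the charts (B2), where its constants are uniform. If $|w|\le\ell^2$ and $|V_J\mathcal L_*w|\le C_J\ell^{-|J|}$ on $B(y,\ell)$ for all $J$, then
$$|V_Jw|\le C'_J\,\ell^{2-|J|}\quad\text{on }B(y,\ell/2).\tag{A.1}$$
Each $C'_J$ depends on only finitely many of the $C_J$.

For $f\in C_c^\infty$, let $\Gamma f(y)=E^y\int_0^\infty f(\xi_t)\,dt$, where $\xi$ is the diffusion generated by $\mathcal L_*$. Then $\Gamma f$ is smooth and $\mathcal L_*\Gamma f=-f$. If $f$ is supported in a ball of radius $\ell$, then $|\Gamma f|\le2\ell^2\|f\|_\infty$.

**Lemma A.1.** Let $B=B(x,r)$, $f\in C_c^\infty(3B)$, $|f|\le1$ and $w=\Gamma f$.

(a) $\|V^2w\|_{L^2(3B)}\le C\|f\|_2$.

(b) Let $y\in2B$ and $\ell\le r$. If $|V_Jf|\le C_J\ell^{-|J|}$ on $B(y,\ell)$, then $\operatorname{osc}_{B(y,\rho)}V^2w\le C\rho/\ell$ for $\rho\le\ell/4$.

(c) On $B$ we have $r^{-2}|w|+r^{-1}|Vw|\le\varpi(\|f\|_1/|B|)$, for a fixed increasing function $\varpi$ with $\varpi(0+)=0$.

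*Proof.* The semigroup of $\mathcal L_*$ is bounded on $L^1$ and $L^2$ for bounded times. This and the Rothschild–Stein estimate give (a).

For (b), use cutoffs to write $f=\sum_{i\ge0}f_i$, where $f_i$ is supported in $B(y,2^i\ell)$ and, for $i\ge1$, vanishes on $B(y,2^{i-2}\ell)$. By (A.1), the oscillation of $V^2\Gamma f_i$ on $B(y,\rho)$ is at most $C\rho/(2^i\ell)$. Sum over $i$.

The same decomposition, with $\ell\to0$, gives $|Vw|\le Cr$. Apply this bound to the part of $f$ in $B(y,4\rho)$, and apply (A.1) to the remaining annuli. We obtain
$$\operatorname{osc}_{B(y,\rho)}w\le C\rho r,\qquad\operatorname{osc}_{B(y,\rho)}Vw\le C\rho\log(er/\rho).$$
Also $\|w\|_{L^1(2B)}\le Cr^2\|f\|_1$. Hence $r^{-2}w$ is uniformly small on $\frac32B$ when $\|f\|_1/|B|$ is small. Integrating along the flow of $V_i$ gives the same conclusion for $r^{-1}V_iw$ on $B$. $\square$

A *concentrating sequence* consists of balls $B_n$ of radii $r_n$, measures $\mu_n$, Borel coefficients $a_n,b_n$ obeying (A2), functions $\phi_n\in C_c^\infty(B_n;[0,1])$ and Borel sets $F_n$, such that for some $D<\infty$:

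1. $\int(V_0\psi+\frac12a_n:V^2\psi+b_n\cdot V\psi)\,d\mu_n=0$ for all $\psi\in C_c^\infty(2B_n)$;
2. $|V_J\phi_n|\le Dr_n^{-|J|}$ for $|J|\le2$;
3. $\nu_n=\phi_n\mu_n$ has mass $|B_n|$, and $\mu_n(2B_n)\le D|B_n|$;
4. $|F_n|+\nu_n(F_n^c)=o(|B_n|)$;
5. $|B_n|^{-1}\int a_n\,d\nu_n$ converges to a matrix, called the *mean* of the sequence.

**Lemma A.2.** There is no concentrating sequence.

*Proof.* Suppose there is one. Let $a_*$ have maximal Hilbert–Schmidt norm in the closure of the set of all means.

Fix $R\ge4$ and $\eta>0$. Take a sequence whose mean $\bar a$ satisfies $|\bar a-a_*|\le\eta$, and let $D$ be its constant. Then fix a large $\Lambda$. We omit the index $n$.

Let $\Omega$ be the union of the balls $B'$ with $\nu(B')>\Lambda|B'|$. Then $|\Omega|\le C|B|/\Lambda$, and $\nu\le C\Lambda\,dx$ on $\Omega^c$. By condition 4,
$$\nu(\Omega^c)=o(|B|).\tag{A.2}$$
Take a Whitney cover $B_j=B(y_j,r_j)$ of $\Omega$, with partition of unity $\chi_j$. Then
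$$\nu(B_j)\le C\Lambda|B_j|,\qquad r_j\le C\Lambda^{-1/Q}r,\qquad 2B_j\subset2B .$$
Put $p_j=|B|^{-1}\int\chi_j\,d\nu$. When $p_j>0$, let $a_j$ be the average of $a$ with respect to $\chi_j\nu$.

**Step 1: the $a_j$ are close to $a_*$.** Fix $\varepsilon>0$, and let $\varepsilon_n\to0$ slowly. Discard the indices $j$ for which
$$\int\chi_j\,d\nu\le\varepsilon\,\mu(2B_j),\qquad\text{or}\qquad|F\cap B_j|>\varepsilon_n|B_j|,\qquad\text{or}\qquad\int_{F^c}\chi_j\,d\nu>\varepsilon_n\int\chi_j\,d\nu .$$
By bounded overlap and conditions 3 and 4, their total weight $\sum p_j$ is at most $CD\varepsilon+o(1)$.

Any choice of a remaining index $j=j(n)$ gives a new concentrating sequence, with ball $B_j$ and cutoff $\phi\chi_j$, after normalizing $\mu$ and passing to a subsequence. By maximality, $|a_j|\le|a_*|+o(1)$, uniformly over the remaining indices.

Letting $\varepsilon\to0$, we find $\limsup\sum p_j|a_j|^2\le|a_*|^2$. By (A.2), $\sum p_j\to1$ and $\sum p_ja_j\to\bar a$. Hence
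$$\limsup_n\sum_jp_j|a_j-a_*|^2\le2\,a_*:(a_*-\bar a)\le C\eta .\tag{A.3}$$

**Step 2: a test function.** Choose $s\le r/4$, depending on $n$, so small that $\sum_{r_j<s}p_j\le1/n$. Using a partition of unity at scale $s$, choose a smooth $f$ such that:

- $0\le f\le1$ and $|V_Jf|\le C_Js^{-|J|}$;
- $f=1$ on $\bigcup_{r_j\ge s}RB_j$;
- $f$ is supported in $\bigcup_{r_j\ge s}(R+1)B_j$.

For large $\Lambda$, the support lies in $3B$ and has measure at most $C_R|B|/\Lambda$. Also $\int f\,d\nu\ge(1-o(1))|B|$.

Let $w=\Gamma f$, with the operator frozen at $a_*$. Insert $\psi=\phi w$ in condition 1. By Lemma A.1(c),
$$\int f\,d\nu\le\frac12\Big|\int(a-a_*):V^2w\,d\nu\Big|+C(1+D)^2\,\varpi(C_R/\Lambda)\,|B| .\tag{A.4}$$

Let $m_j$ be the Lebesgue average of $V^2w$ over $B_j$. Lemma A.1(a) gives a bound independent of $\Lambda$:
$$\sum_jp_j|m_j|^2\le\frac{C\Lambda}{|B|}\|f\|_2^2\le C_R .$$
By Lemma A.1(b), the oscillation of $V^2w$ on $B_j$ is at most $C/R$ if $r_j\ge s$, and at most $C$ otherwise. Together with (A.3), this yields
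$$\frac1{|B|}\Big|\int_\Omega(a-a_*):V^2w\,d\nu\Big|\le\sum_jp_j|a_j-a_*||m_j|+\frac CR+\frac Cn\le C_R\sqrt\eta+\frac CR+o(1).$$
The integral over $\Omega^c$ is at most $C\nu(\Omega^c)^{1/2}\Lambda^{1/2}\|f\|_2=o(|B|)$.

Dividing (A.4) by $|B|$ and letting $n\to\infty$, we obtain
$$1\le\frac CR+C_R\sqrt\eta+C(1+D)^2\varpi(C_R/\Lambda).$$
Choose first $R$ large, then $\eta$ small, which determines $D$, and finally $\Lambda$ large. This is a contradiction. $\square$

*Proof of Proposition 3.1.* Suppose the statement is false. Then there are balls $B_n$, sets $A_n\subset B_n$ and admissible processes, starting at points $y_n$ in the closure of $\frac12B_n$, whose occupation measures $\mu_n$ satisfy
$$|B_n\setminus A_n|=o(|B_n|),\qquad\mu_n(A_n)=o(r_n^2).$$
Let $a_n$ and $b_n$ be the densities, with respect to $\mu_n$, of the occupation measures weighted by $a_t$ and $b_t$. They obey (A2). By Itô's formula, the equation in condition 1 holds away from $y_n$.

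By (2.2) and (2.3), there is $\varepsilon>0$ such that, with probability at least $\frac12$, the process stays in $B(y_n,r_n/4)$ up to time $\varepsilon r_n^2$. During the second half of that interval its distance from $y_n$ is at least $\sqrt{\varepsilon/2}\,r_n$. By doubling, there is a ball $B_n'\subset B_n$, of radius comparable to $r_n$, such that
$$y_n\notin2B'_n,\qquad\mu_n(\tfrac12B'_n)\ge cr_n^2,\qquad\mu_n(2B_n')\le Cr_n^2 .$$
Take a cutoff $\phi_n$ for $B'_n$, put $F_n=B'_n\setminus A_n$, normalize $\mu_n$ and pass to a subsequence. This gives a concentrating sequence, contradicting Lemma A.2. $\square$
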